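# The Airy line ensemble at the edge of nonintersecting Brownian bridges with arbitrary boundary data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $n$ nonintersecting Brownian bridges whose starting and ending configurations are bounded and converge to arbitrary measures, at an arbitrary rate, possibly with outliers. We give a formula for the limit of the top path. This limit is analytic and strictly concave on one interval of times $T$, and affine on each side of $T$. At every time in $T$ the top paths converge to the Airy line ensemble, and this fails at almost every other time. A mild lower bound on the mass near the two top endpoints gives $T=(0,1)$. This removes the analyticity, non-criticality and rigidity assumptions from Huang's edge universality theorem, and replaces its one-time limit by the full space-time limit.

## 1. Introduction

Let $x_1(t)>\dots>x_n(t)$, $0<t<1$, be Brownian bridges of variance $1/n$ per unit time, from $a_1\ge\dots\ge a_n$ to $b_1\ge\dots\ge b_n$, conditioned not to intersect. Coinciding endpoints are treated as a weak limit. The endpoints depend on $n$, and our only assumption is the following.

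**(H)** All $a_i,b_i$ lie in a fixed interval $[-M,M]$. As $n\to\infty$,
$$\frac1n\sum_i\delta_{a_i}\to\mu,\qquad \frac1n\sum_i\delta_{b_i}\to\nu,\qquad a_1\to\alpha,\qquad b_1\to\beta .$$

Every bounded sequence of boundary data satisfies (H) along a subsequence. Under (H), the empirical measure of $x(t)$ converges in probability to a deterministic measure $\rho_t$ that depends only on $\mu,\nu$. This is due to Guionnet and Zeitouni [GZ, G]; see also [H, §§1–2]. We set $\rho_0=\mu$ and $\rho_1=\nu$.

### 1.1. Previous results

For general data at both ends, the best edge result I know of is Huang's [H, Theorem 1.1]. It gives the Airy point process at one fixed time, at a square-root edge of $\rho_t$, under these assumptions:

- The solution of the associated complex Burgers equation extends beyond time 1. In particular $\nu$ has an analytic density.
- $\nu$ is supported on one interval and is non-critical.
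- The $b_i$ are rigid at the optimal scale, up to logarithms.
- The Stieltjes transform of the $a_i$ converges at rate $(\log n)^{O(1)}/n$ away from $\operatorname{supp}\mu$.

Cases with two starting and two ending points were treated by Riemann–Hilbert methods [DKV, DK]. Bulk universality between walls, for smooth limit shapes, is proved in [AH2]. Regularity of the boundary of the limit shape, under nondegeneracy assumptions, is studied in the language of mean field games in [CMP, Mu].

Much more is known when all the $b_i$ coincide, because the model is then a transform of Dyson Brownian motion [CP, AdH, NV]. For Dyson Brownian motion and related Markov chains with general initial data, Huang, Xu and Xu [HXX] recently proved convergence to the Airy$_\beta$ line ensemble at regular edges. These results do not cover general prescribed terminal data.

### 1.2. Results

Let $U$ be a unitary matrix whose density with respect to Haar measure is proportional to $\exp(n\sum_{i,j}a_ib_j|U_{ij}|^2)$. Define
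$$\pi_n=\frac1n\sum_{i,j}\mathbb E|U_{ij}|^2\,\delta_{(a_i,b_j)},\qquad H_n(z,w)=\int\frac{\pi_n(dp,dq)}{(z-p)(w-q)},$$
$$e_n(t)=\min\{(1-t)z+tw:\ z>a_1,\ w>b_1,\ H_n(z,w)\le1\}.$$
These quantities are explicit. Morozov's formula [Mo, E], which we will not need, gives for distinct endpoints
$$1-H_n(z,w)=\det\Big[\Big(1-\frac1{n(z-a_i)(w-b_j)}\Big)e^{na_ib_j}\Big]\Big/\det\big[e^{na_ib_j}\big].$$

In §4 we show that $\pi_n$ converges to a coupling $\pi$ of $\mu$ and $\nu$ that depends only on $\mu,\nu$. Define $H$ from $\pi$ in the same way, and put
$$e(t)=\inf\{(1-t)z+tw:\ z>\alpha,\ w>\beta,\ H(z,w)\le1\}.\tag{1}$$
Let $T$ be the set of $t\in(0,1)$ for which this infimum is attained. Let $(\mathcal A_i)_{i\ge1}$ be the stationary Airy line ensemble [CH].

**Theorem 1.** Assume (H).

**(a) The edge.** For each $t\in(0,1)$, $e_n(t)\to e(t)$, and $x_1(t)\to e(t)$ in probability. The function $e$ is analytic with $e''<0$ on $T$, and affine on each component of $(0,1)\setminus T$. If $H(\alpha+,\beta+)\le1$, then $T$ is empty. Otherwise $T$ is a nonempty open interval $(t_-,t_+)$, and
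$$t_-=0\iff\int\frac{\mu(dp)}{(\alpha-p)^2}=\infty,\qquad t_+=1\iff\int\frac{\nu(dq)}{(\beta-q)^2}=\infty.$$

**(b) Universality.** Let $t\in T$, and put $c=\sqrt{-2e''(t)}$, $N=(cn)^{2/3}$ and $\theta=2n/N^2$. The density of $\rho_t$ is asymptotic to $\frac c\pi\sqrt{e(t)-x}$ as $x\uparrow e(t)$. Moreover
$$\mathcal L^n_i(\tau):=N\big(x_i(t+\theta\tau)-e_n(t)-\theta\tau\,e_n'(t)\big)\ \Longrightarrow\ \mathcal A_i(\tau)-\tau^2,\tag{2}$$
jointly for finitely many $i$, in the topology of locally uniform convergence in $\tau$.

**(c) Sharpness.** For almost every $t\in(0,1)\setminus T$, the convergence (2) fails for every constant $c>0$ and every deterministic centering that is affine in $\tau$.

**Corollary 2.** Assume (H). In each of the following cases $T=(0,1)$, so (2) holds at every time.

1. $\mu([\alpha-h,\alpha])/h^2\to\infty$ and $\nu([\beta-h,\beta])/h^2\to\infty$ as $h\downarrow0$.
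2. $\alpha=\max\operatorname{supp}\mu$, $\beta=\max\operatorname{supp}\nu$, and every $\rho_t$ with $0<t<1$ has a square-root upper edge.

The lower edge is handled by reflection. Case 1 includes any fixed numbers of starting and ending points with positive limiting weights, a problem described as challenging in [H]. It also includes uniform measures, the Cantor measure, and all densities that vanish at the top endpoint with an exponent less than 1. Nothing is required away from that endpoint.

Case 2 contains the setting of [H], whose theorem is stated in terms of a square-root edge. Some condition on the edge is needed. For example, if all $b_i=0$, then $H(z,w)=w^{-1}\int(z-p)^{-1}d\mu$ and $t_-=(1+\int(\alpha-p)^{-2}d\mu)^{-1}$, which can be positive.

The centering in (2) has to depend on $n$, since adding $1/\log n$ to all endpoints preserves (H). I do not prove a rate for $e_n\to e$. Where Huang's theorem applies, comparing it with (2) gives $e_n(t)=e(t)+o(n^{-2/3})$.

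### 1.3. Method

At time $t$ the particles are the eigenvalues of a random matrix $C$ plus an independent GUE matrix. We must show that the spectrum of $C$ stays away from the relevant saddle point, and that the randomness of $C$ moves the edge by $o(n^{-2/3})$.

The main tool is an exact identity for the bridges (§4). It gives the mean Stieltjes transform explicitly, up to an error $O(n^{-2})$ (§5). As in Haagerup and Thorbjørnsen [HT], this precision is enough to exclude single eigenvalues. Complex analysis then gives both required facts (§6). No local law is used.

## 2. Preliminaries

Write $\mathbb H$ for the upper half-plane, $\operatorname{tr}=\frac1n\operatorname{Tr}$, and $G_Y(z)=\operatorname{tr}(z-Y)^{-1}$. The principal logarithm is $\operatorname{Log}$. A holomorphic function is called *real* if it is real on the real axis. "With high probability" means with probability tending to 1.

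**The matrix model.** Let $A=\operatorname{diag}(a)$ and $B=U\operatorname{diag}(b)U^*$. Let $W_t$ be an independent Hermitian Brownian bridge from 0 to 0, with $\mathbb E|(W_t)_{ij}|^2=t(1-t)/n$. Then $x(\cdot)$ is the eigenvalue process of
$$X_t=(1-t)A+tB+W_t.\tag{3}$$
This is known; see [K], and [G] for the limiting version. We recall the reason. The eigenvalues of Hermitian Brownian motion started at $A$ are a Doob transform of independent Brownian motions killed at collision. Conditioning the spectrum at time 1 to be $b$ therefore gives the nonintersecting bridges. By Weyl's integration formula, it also gives the terminal matrix the law of $B$. The law of (3) is continuous in $(a,b)$, which covers coinciding endpoints.

All moments of $\|X_t\|$ are bounded uniformly in $n$ and $t$, and $\|X_t\|\le M+2$ with high probability.

**Log-concavity.** The next argument is in the spirit of [W]. Take distinct endpoints, and let $y$ be the vector of values of the *independent* bridges at finitely many times. The paths are the linear interpolation of $y$ plus an independent Gaussian process, and nonintersection is a convex constraint. By Prékopa's theorem, applied on finer and finer time grids, the conditional probability of nonintersection is log-concave in $y$.

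So each finite-dimensional law of $x$ has a log-concave density with respect to the corresponding Gaussian law. By the Brascamp–Lieb inequalities [BL, Theorems 4.1 and 5.1], it inherits the Gaussian Poincaré inequality and the Gaussian bounds on centered moments of linear functionals:
$$\operatorname{Var}f(x(t))\le\frac1n\mathbb E|\nabla f(x(t))|^2,\qquad \mathbb E|\mathring x_i(s)-\mathring x_i(r)|^4\le\frac{3(s-r)^2}{n^2}.\tag{4}$$
Here $\mathring x_i=x_i-\mathbb Ex_i$, and $f$ has bounded continuous gradient. Each $x_i(t)$ also has a log-concave law. These facts pass to coinciding endpoints by taking limits.

A tight family of log-concave laws on $\mathbb R$ has uniformly exponential tails. Hence, for such laws, convergence in distribution implies convergence of means.

**The Gibbs property.** Given everything else, the top $k$ paths on $[r,s]$ are Brownian bridges conditioned to avoid each other and the floor $x_{k+1}$. Removing the floor lowers them stochastically [CH, Lemma 2.6]. Without a floor their sum has affine mean, as one sees by taking the trace in (3). Consequently
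$$t\mapsto\mathbb E[x_1(t)+\dots+x_k(t)]\quad\text{is concave on }[0,1].\tag{5}$$

To pass from one time to several, we use the following theorem of Aggarwal and Huang, rescaled to variance 2.

**Theorem A** [AH1]. Let $(\mathcal L_i)_{i\ge1}$ be a line ensemble on $\mathbb R$ with the Brownian Gibbs property of variance 2. Suppose that for each $\varepsilon>0$ there is $K_\varepsilon$ such that
$$\mathbb P\big(|\mathcal L_1(\tau)+\tau^2|\le\varepsilon\tau^2+K_\varepsilon\big)\ge1-\varepsilon\quad\text{for all }\tau.$$
Then $\mathcal L$ has the law of $(\mathcal A_i(\tau)-\tau^2+\mathfrak l\tau+\mathfrak c)_{i,\tau}$ for some random pair $(\mathfrak l,\mathfrak c)$ independent of $\mathcal A$.

## 3. The curve $H=1$

**Lemma 3.** Let $\pi$ be any probability measure on $[-M,\alpha]\times[-M,\beta]$, with marginals $\mu,\nu$. Define $e$ and $T$ by (1). Then all statements of Theorem 1(a) after its first sentence hold. For $t\in T$ the minimizer $(z_t,w_t)$ is unique. Also
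$$0\le e(t)-(1-t)\alpha-t\beta\le2\sqrt{t(1-t)}.\tag{6}$$

*Proof.* The bound (6) follows from $H\le1/((z-\alpha)(w-\beta))$.

On the quadrant $z>\alpha$, $w>\beta$, the function $H$ is analytic, has $H_z,H_w<0$, and has positive definite Hessian. So the feasible set $\mathcal K$ in (1) is convex. The function $\phi(z)=\inf\{w:(z,w)\in\mathcal K\}$ is finite, convex and nonincreasing on $(\alpha,\infty)$, and
$$e(t)=\inf_{z>\alpha}\,[(1-t)z+t\phi(z)].$$
If $H(\alpha+,\beta+)\le1$, then $\mathcal K$ is the whole open quadrant, $T$ is empty, and $e$ is affine.

Otherwise $\{\phi>\beta\}$ is a nonempty interval $(\alpha,z_+)$, and $\{H=1\}$ is the graph of $\phi$ over it. There $\phi$ is analytic, with
$$\phi'=-H_z/H_w<0,\qquad \phi''=-(H_{zz}+2H_{zw}\phi'+H_{ww}\phi'^2)/H_w>0.$$
The minimizers in (1) are exactly the points of this graph with $t=1/(1-\phi'(z))$. This equation defines an increasing analytic diffeomorphism from $(\alpha,z_+)$ onto an interval $T=(t_-,t_+)$. On $T$ we have $e'(t)=w_t-z_t$, so $e''<0$.

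For $0<t\le t_-$ the function $(1-t)z+t\phi(z)$ is increasing. So $e(t)=(1-t)\alpha+t\phi(\alpha+)$, which is affine in $t$.

It remains to decide when $t_->0$, that is, when $\phi'$ is bounded. If $\phi'$ is bounded, then $\phi(\alpha+)<\infty$. The same is true if $\int(\alpha-p)^{-2}d\mu<\infty$, because $\phi(z)-\beta\le\int(z-p)^{-1}d\mu$. Now suppose $\phi(\alpha+)<\infty$, and let $z\downarrow\alpha$ along the graph. Then $w-q$ stays between two positive constants. Hence $|H_w|\asymp H=1$ and $|\phi'(z)|\asymp\int(z-p)^{-2}d\mu$. This proves the criterion for $t_-$. The statements about $t_+$ are symmetric. ∎

For $t\in T$ put
$$F(\xi,v)=1-H\big(z_t+\xi-tv,\ w_t+\xi+(1-t)v\big).$$
Then $F(0,0)=\partial_vF(0,0)=0$, while $\kappa_1=\partial_\xi F(0,0)$ and $\kappa_2=-\frac12\partial_v^2F(0,0)$ are positive. Near the origin the curve $F=0$ is $\xi=(\kappa_2/\kappa_1)v^2+O(v^3)$. The objective in (1) at time $t+h$ equals $e(t)+\xi+h(w_t-z_t+v)$. Minimizing over $v$ gives
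$$c^2=-2e''(t)=\kappa_1/\kappa_2.\tag{7}$$

Lemma 3 and (7) also apply to $\pi_n$, with $a_1,b_1$ in place of $\alpha,\beta$. Since $\pi_n$ has an atom at $(a_1,b_1)$, the minimum defining $e_n(t)$ is attained for every $t\in(0,1)$.

## 4. An exact identity

**Proposition 4.** For $z,w\in\mathbb H$ and $\ell(s)=(1-s)z+sw$,
$$\mathbb E\exp\Big(-\frac1n\sum_{i=1}^n\int_0^1\frac{ds}{(\ell(s)-x_i(s))^2}\Big)=1-H_n(z,w).\tag{8}$$

*Proof.* Put $R_s=(\ell(s)-X_s)^{-1}$ and $D_{r,s}=1-(s-r)\operatorname{tr}(R_rR_s)$. The norms $\|R_s\|$ have a deterministic bound, and $\mathbb ED_{0,1}=1-H_n(z,w)$. Let $\mathcal F_s=\sigma(X_u:u\le s)$. We claim that for $0\le r<s<1$ and bounded $\mathcal F_r$-measurable $\Xi$,
$$\mathbb E[\Xi\,D_{r,s}D_{s,1}]=\mathbb E[\Xi\,D_{r,1}].\tag{9}$$

Given $\mathcal F_r$ and $B$, the matrix
$$Z=X_s-\frac{(1-s)X_r+(s-r)B}{1-r}=\frac{(1-s)R_r^{-1}+(s-r)R_1^{-1}}{1-r}-R_s^{-1}$$
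is a GUE matrix with entry variance $\frac{(s-r)(1-s)}{n(1-r)}$. The second equality holds because $\ell$ is affine. The derivative of $(R_rR_sR_1)_{ji}$ with respect to $Z_{ji}$ is $(R_rR_s)_{jj}(R_sR_1)_{ii}$. So Gaussian integration by parts gives
$$(1-r)\,\mathbb E[\Xi\operatorname{tr}(ZR_rR_sR_1)]=(s-r)(1-s)\,\mathbb E[\Xi\operatorname{tr}(R_rR_s)\operatorname{tr}(R_sR_1)].$$
By the second expression for $Z$,
$$(1-r)\operatorname{tr}(ZR_rR_sR_1)=(1-s)\operatorname{tr}(R_sR_1)+(s-r)\operatorname{tr}(R_rR_s)-(1-r)\operatorname{tr}(R_s^{-1}R_rR_sR_1).$$

Given $\mathcal F_s$, the matrix $B$ has density proportional to $\exp(-\frac{n}{2(1-s)}\operatorname{Tr}(B-X_s)^2)$ with respect to the invariant measure on its conjugacy class. This law is invariant under conjugation by $e^{i\vartheta X_s}$ for all real $\vartheta$. Hence $\mathbb E[R_1\mid\mathcal F_s]$ commutes with $R_s$. Under the expectation we may therefore replace $\operatorname{tr}(R_s^{-1}R_rR_sR_1)$ by $\operatorname{tr}(R_rR_1)$. Rearranging gives (9).

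Iterating (9) gives $\mathbb ED_{0,1}=\mathbb E\prod_{j=1}^kD_{(j-1)/k,\,j/k}$. As $k\to\infty$, the product converges boundedly to $\exp(-\int_0^1\operatorname{tr}R_s^2\,ds)$. ∎

Letting $n\to\infty$ in (8) shows that, on $\mathbb H^2$,
$$1-H_n(z,w)\to\exp\Big(-\int_0^1\!\!\int\frac{\rho_s(dy)}{(\ell(s)-y)^2}\,ds\Big).$$
This limit determines all moments of any limit point of $\pi_n$. So $\pi_n$ converges to a measure $\pi$ that depends only on $\mu,\nu$.

**Notation for the rest of §§4–6.** Fix a sequence $t_n\to t\in(0,1)$. Put $E_n=e_n(t_n)$ and $E=e(t)$. Let $(z_n,w_n)$ be the minimizer for $E_n$, and set
$$F_n(\xi,v)=1-H_n\big(z_n+\xi-t_nv,\ w_n+\xi+(1-t_n)v\big).$$

**Lemma 5.** The points $(z_n,w_n)$ are bounded, and $E_n\to E$. If $t\in T$, then $(z_n,w_n)\to(z_t,w_t)$ and $e_n''(t_n)\to e''(t)$. In that case also $F_n\to F$ locally uniformly on $\{|\operatorname{Re}\xi|,|\operatorname{Re}v|<\varepsilon\}$ for some $\varepsilon>0$.

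*Proof.* Boundedness follows from (6). If $(z,w)\in\mathcal K$ and $\varepsilon>0$, then $(z+\varepsilon,w+\varepsilon)$ is feasible for $H_n$ when $n$ is large. So $\limsup E_n\le E$.

If $(z,w)$ is a limit point of $(z_n,w_n)$, then $H(z+\varepsilon,w+\varepsilon)\le1$ for all $\varepsilon>0$. So $(z,w)\in\overline{\mathcal K}$, and $E_n\to E$.

If $t\in T$, the midpoint of $(z,w)$ and $(z_t,w_t)$ lies in $\mathcal K$ and is a minimizer. By uniqueness, $(z,w)=(z_t,w_t)$. The rest follows from $\pi_n\to\pi$ and (7). ∎

## 5. The mean Stieltjes transform

For $\operatorname{Re}\xi>0$ define
$$g_n(E_n+\xi)=-\frac1{2\pi}\int_{\mathbb R}\operatorname{Log}F_n(\xi,iy)\,dy.\tag{10}$$
If $\operatorname{Re}\xi\ge\varepsilon$, positivity of $\pi_n$ gives
$$|1-F_n(\xi,iy)|\le H_n(z_n+\varepsilon,w_n)\le\frac{z_n+M}{z_n+M+\varepsilon}.$$
Also $1-F_n(\xi,iy)=O(y^{-2})$ as $|y|\to\infty$. So $g_n$ is real and holomorphic on $\{\operatorname{Re}x>E_n\}$. On each compact subset of $\{\operatorname{Re}x>E\}$ it is bounded uniformly for large $n$.

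**Proposition 6.** Locally uniformly on $\mathcal D=\{x\in\mathbb H:\operatorname{Re}x>E\}$,
$$\mathbb EG_{X_{t_n}}(x)=g_n(x)+O(n^{-2}).$$

*Proof.* Let $x$ range over a bounded open rectangle $\mathcal O$ that contains $E+2+2i$ and has closure in $\mathcal D$. Implied constants depend on $\mathcal O$. For real $v$ put
$$Y(x,v)=\int_0^1G_{X_s}'\big(x+(s-t_n)v\big)\,ds.$$
Then $|Y|\le(\operatorname{Im}x)^{-2}$. By (8), $\mathbb Ee^Y=1-H_n(x-t_nv,\,x+(1-t_n)v)$.

*Step 1: taking the logarithm.* For real $u,y$ we have
$$|x+u-y|^{-1}=O\Big(\frac{1+|y|}{1+|u|}\Big).\tag{11}$$
With (4), this gives $\operatorname{Var}G'_{X_s}(x+u)=O(n^{-2}(1+|u|)^{-6})$. It also gives $\mathbb E|G'_{X_s}(x+u)|=O((1+|u|)^{-2})$. Integrating in $s$, with Minkowski's inequality for the variance, we obtain
$$\mathbb EY=O\big((1+|v|)^{-1}\big),\qquad\operatorname{Var}Y=O\big(n^{-2}(1+|v|)^{-2}\big).$$
Since $Y$ is bounded, $\mathbb Ee^{Y-\mathbb EY}=1+O(\operatorname{Var}Y)$. So for large $n$ we may define
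$$L_n(x,v)=\mathbb EY+\operatorname{Log}\mathbb Ee^{Y-\mathbb EY}=\mathbb EY+O\big(n^{-2}(1+|v|)^{-2}\big).\tag{12}$$
This is a logarithm of $\mathbb Ee^Y$. It is holomorphic in $x$, continuous in $v$, and tends to 0 as $|v|\to\infty$. For large $|v|$ it is therefore the principal logarithm, and is $O(v^{-2})$. Hence
$$\tilde g_n(x)=\frac1{2\pi i}\int_{\mathbb R}L_n(x,v)\,dv$$
is holomorphic on $\mathcal O$.

*Step 2: integrating over slopes.* Integrate first in $v$, then substitute $u=(s-t_n)V$. This gives
$$\int_{-V}^V\mathbb EY\,dv=\int_{-t_nV}^{(1-t_n)V}2\,\mathbb E\operatorname{tr}\big(u^2-(x-X_{t_n+u/V})^2\big)^{-1}du.$$
By (11) the integrand is $O((1+|u|)^{-2})$. For $\zeta\in\mathbb H$ we have $\int_{\mathbb R}2(u^2-\zeta^2)^{-1}du=2\pi i/\zeta$. By dominated convergence and continuity of $X$, the limit as $V\to\infty$ is $2\pi i\,\mathbb EG_{X_{t_n}}(x)$. With (12), we get $\mathbb EG_{X_{t_n}}=\tilde g_n+O(n^{-2})$ on $\mathcal O$.

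*Step 3: $\tilde g_n=g_n$.* Both functions are holomorphic on $\mathcal O$ for large $n$. So it suffices to take $x=E_n+\xi$ with $\operatorname{Re}\xi,\operatorname{Im}\xi>1$. We have $\mathbb Ee^{Y(x,\,v+w_n-z_n)}=F_n(\xi,v)$ for real $v$.

For $v$ in the closed second or fourth quadrant, one factor in the denominator of $H_n$ has real part at least $\operatorname{Re}\xi$, and the other has imaginary part at least $\operatorname{Im}\xi$. So in these quadrants
$$|1-F_n(\xi,v)|\le(\operatorname{Re}\xi\operatorname{Im}\xi)^{-1}<1.$$
It follows that $L_n(x,v+w_n-z_n)=\operatorname{Log}F_n(\xi,v)$ for all real $v$. The latter function is holomorphic in the two quadrants and is $O(|v|^{-2})$. Rotating the real line to $v=-iy$, $y\in\mathbb R$, turns $\tilde g_n$ into (10). ∎

The next lemma turns such an estimate into the absence of eigenvalues. For an open disc $D$ with real center $y_0$, put
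$$S(D)=\{\zeta\in D:\ \pi/16<\arg(\zeta-y_0)<\pi/8\}.$$

**Lemma 7.** Let $\eta_n$ be probability measures on $\mathbb R$, with Stieltjes transforms $G_n(\zeta)=\int(\zeta-y)^{-1}\eta_n(dy)$. Let $h_n$ be real, holomorphic and uniformly bounded on $D$. Suppose $G_n=h_n+O(n^{-2})$ locally uniformly on $S(D)$. Then $\eta_n([y_0-r,y_0+r])=O(n^{-3/2})$ for some $r>0$.

*Proof.* Take $y_0=0$, and let $D$ have radius $2R$. Define $r$ by $16r^2/R^2=1600^{-3}$. Put $\zeta_1=re^{3\pi i/32}$ and, for an integer $k\ge1$,
$$\varphi(\zeta)=\Big(\frac{4r^2}{(\zeta-\zeta_1)(\zeta-\bar\zeta_1)}\Big)^k.$$
This function is positive on $\mathbb R$ and at least 1 on $[-r,r]$.

Let $\Gamma$ consist of the circles of radius $r/20$ about $\zeta_1$ and $\bar\zeta_1$. The first circle lies in $S(D)$, so by symmetry $G_n-h_n=O(n^{-2})$ on $\Gamma$. We have $|\varphi|\le1600^k$ on $\Gamma$, and $|\varphi|\le1600^{-3k}$ on $|\zeta|=R$. By the residue theorem,
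$$\int\varphi\,d\eta_n=-\frac1{2\pi i}\oint_\Gamma\varphi\,G_n\,d\zeta=-\frac1{2\pi i}\oint_{|\zeta|=R}\varphi\,h_n\,d\zeta+O(1600^kn^{-2}).$$
This is $O(1600^{-3k}+1600^kn^{-2})$, with constants independent of $k$. Choose $k$ with $1600^k\asymp n^{1/2}$. ∎

Apply Lemma 7 at each $y_0>E$, with $\eta_n$ the mean empirical measure of $X_{t_n}$ and $h_n=g_n$. The expected number of particles near $y_0$ is then $O(n^{-1/2})$. By compactness and the bound on $\|X_{t_n}\|$, for each $\varepsilon>0$,
$$x_1(t_n)\le E+\varepsilon\quad\text{with high probability}.\tag{13}$$
In particular $\operatorname{supp}\rho_t\subset(-\infty,E]$. Also $\|X_{t_n}-X_t\|\to0$ in probability. So by Proposition 6 and Vitali's theorem, $g_n$ converges locally uniformly on $\{\operatorname{Re}x>E\}$ to the Stieltjes transform $g$ of $\rho_t$.

**Lemma 8.** Let $t\in T$. On a fixed disc about 0 there are real holomorphic functions $\gamma_n$, converging uniformly to a function $\gamma$ with $\gamma'(0)=-c$, such that for large $n$
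$$g_n(E_n+u^2)=\gamma_n(u)\qquad\text{when }|\arg u|<\pi/4.$$

*Proof.* Call a sequence of functions of $\xi$ *regular* if the functions are real, holomorphic and uniformly convergent on a fixed disc about 0.

Choose a small $r>0$ such that the double zero at 0 is the only zero of $F(0,\cdot)$ in $|v|\le2r$. For $y\ne0$ we have $|1-F(0,iy)|<H(z_t,w_t)=1$. So $|1-F_n(\xi,iy)|$ is at most a constant less than 1 for $|y|\ge r$, small complex $\xi$ and large $n$. The part $|y|\ge r$ of (10) is therefore regular.

By Rouché's theorem, for $\xi$ in a fixed small disc and large $n$, the function $F_n(\xi,\cdot)$ has exactly two zeros $v_\pm$ in $|v|\le2r$, and $|v_\pm|<r/2$. If $\Lambda$ is real and holomorphic on $|v|<r$, then
$$\Lambda(v_+)+\Lambda(v_-)=\frac1{2\pi i}\oint_{|v|=3r/4}\Lambda\,\frac{\partial_vF_n}{F_n}\,dv$$
is regular. In particular $v_++v_-$, $v_+v_-$ and $d_n(\xi)=(v_+-v_-)^2/4$ are regular. Write
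$$F_n(\xi,v)=V_n(\xi,v)\,(v_+-v)(v-v_-).$$
The functions $V_n$ are holomorphic and zero-free on a fixed bidisc. They converge to a zero-free limit, and $V_n(0,0)\to\kappa_2$.

At $\xi=0$ both zeros vanish, since $F_n(0,0)=\partial_vF_n(0,0)=0$. Also $v_+v_-=-F_n(\xi,0)/V_n(\xi,0)$. Hence $d_n(0)=0$ and, by (7), $d_n'(0)\to\kappa_1/\kappa_2=c^2$. For real $\xi>0$ we have $F_n(\xi,0)>0$, so the zeros are real and can be labelled so that $v_-<0<v_+$.

For real $v$,
$$\int_{-r}^r\log|v-iy|\,dy=\pi|v|+\Lambda(v),\qquad\Lambda(v)=r\log(r^2+v^2)-2r-2v\arctan(v/r),$$
and this $\Lambda$ is holomorphic on $|v|<r$. For real $\xi>0$ the imaginary parts of the integrands below are odd in $y$. Therefore
$$\int_{-r}^r\operatorname{Log}F_n(\xi,iy)\,dy=\int_{-r}^r\log V_n(\xi,iy)\,dy+\Lambda(v_+)+\Lambda(v_-)+\pi(v_+-v_-),$$
where $\log V_n$ is the branch that is real at the origin. Thus $g_n(E_n+\xi)=k_n(\xi)-\sqrt{d_n(\xi)}$ with $k_n$ regular. Put $\gamma_n(u)=k_n(u^2)-u\sqrt{d_n(u^2)/u^2}$ and apply the identity theorem. ∎

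In the limit, $g(x)=\gamma(\sqrt{x-E})$ near $E$. By analytic continuation this holds on a disc about $E$ slit along $(-\infty,E]$. Stieltjes inversion gives the asymptotics of the density stated in Theorem 1(b).

## 6. The edge at one time

In this section $t\in T$. Put $\sigma_n=t_n(1-t_n)$, $\sigma=t(1-t)$, and
$$C=(1-t_n)A+t_nB,\qquad X=X_{t_n}=C+W_{t_n},\qquad\omega_n(x)=x-\sigma_ng_n(x).$$

### 6.1. Removing the Gaussian part

**Lemma 9.** Let $\Delta(x)=G_C(\omega_n(x))-g_n(x)$. Locally uniformly on $\mathcal D$,
$$\mathbb E|\Delta|^2=O(n^{-2}),\qquad\omega_n'\,\mathbb E\Delta=O(n^{-2}).$$

*Proof.* Let $R=(x-X)^{-1}$, $m=\mathbb E[G_X(x)\mid C]$ and $\hat\omega=x-\sigma_nm$. Then $\operatorname{Im}\hat\omega\ge\operatorname{Im}x$. Gaussian integration by parts gives $\mathbb E[W_{t_n}R\mid C]=\sigma_n\mathbb E[G_XR\mid C]$. Hence
$$(\hat\omega-C)\,\mathbb E[R\mid C]=I+\sigma_n\mathbb E[(G_X-m)R\mid C].$$
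Multiply by $(\hat\omega-C)^{-1}$ and take the normalized trace. The last term becomes $\sigma_n$ times the conditional covariance of $G_X$ and $\operatorname{tr}((\hat\omega-C)^{-1}R)$. By the Gaussian Poincaré inequality, both have conditional variance $O(n^{-2})$. So $m=G_C(\hat\omega)+O(n^{-2})$, with a deterministic constant.

Put $\delta=m-g_n$. By Proposition 6 and (4), $\mathbb E\delta=O(n^{-2})$ and $\mathbb E|\delta|^2=O(n^{-2})$. For large $n$, Proposition 6 also gives $\operatorname{Im}\omega_n\ge\frac12\operatorname{Im}x$. Since $\hat\omega=\omega_n-\sigma_n\delta$, Taylor's formula gives
$$\Delta=\delta\,\big(1+\sigma_nG_C'(\omega_n)\big)+O(|\delta|^2+n^{-2}).\tag{14}$$
As $\delta$ is bounded, the first claim follows. By Cauchy's formula, also $\mathbb E|\Delta'|^2=O(n^{-2})$.

Differentiating the definition of $\Delta$ gives $\omega_n'(1+\sigma_nG_C'(\omega_n))=1+\sigma_n\Delta'$. So (14) and the Cauchy–Schwarz inequality yield
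$$\omega_n'\,\mathbb E\Delta=\mathbb E\delta+\sigma_n\mathbb E[\delta\Delta']+O(n^{-2})=O(n^{-2}).\qquad∎$$

**Proposition 10.** Let $\Phi_C(\zeta)=\zeta+\sigma_nG_C(\zeta)$. There is $\varepsilon>0$ such that, with high probability, $\Phi_C$ has a real critical point $\zeta_C$ satisfying
$$\varepsilon\le\zeta_C-\lambda\le\varepsilon^{-1}\quad\text{for every eigenvalue }\lambda\text{ of }C,$$
$$\Phi_C(\zeta_C)=E_n+O(n^{-3/4}),\qquad\sigma_n^3\operatorname{tr}(\zeta_C-C)^{-3}=c^{-2}+o(1).$$
The error bounds are deterministic.

*Proof.* Put $\zeta_*=E-\sigma\gamma(0)$.

*Step 1: inverting $\omega_n$.* Let $\zeta_0\ge\zeta_*$. We construct a disc $D$ about $\zeta_0$ and real holomorphic functions $\Phi_n$ on $D$, converging uniformly to a function $\Phi$, with two properties. First, $\Phi(S(D))\subset\mathcal D$. Second, $\omega_n(\Phi_n(\zeta))=\zeta$ on any compact subset of $S(D)$, for large $n$.

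Suppose $\zeta_0>\zeta_*$. The limit $\omega(x)=x-\sigma g(x)$ has $\omega'\ge1$ on $(E,\infty)$, and maps this interval onto $(\zeta_*,\infty)$. Let $\Phi_n$ be the local inverse of $\omega_n$ near the preimage of $\zeta_0$. Then $\Phi(\zeta_0)>E$ and $\Phi'(\zeta_0)>0$, so a small $D$ works.

Suppose $\zeta_0=\zeta_*$. The maps $u\mapsto E_n+u^2-\sigma_n\gamma_n(u)$ converge to a map with value $\zeta_*$ and derivative $\sigma c>0$ at 0. Let $u_n(\zeta)$ be their local inverses, and put
$$\Phi_n=E_n+u_n^2.\tag{15}$$
For small $D$, the limit of $u_n$ maps $S(D)$ into $\{0<\arg u<\pi/4\}$. So both properties hold, by Lemma 8.

In either case put $h_n(\zeta)=(\Phi_n(\zeta)-\zeta)/\sigma_n$. On compact subsets of $S(D)$ we have $G_C-h_n=\Delta\circ\Phi_n$ and $1/\omega_n'(\Phi_n)=\Phi_n'=O(1)$. Lemma 9 gives
$$\mathbb EG_C=h_n+O(n^{-2}),\qquad\mathbb E|G_C-h_n|^2=O(n^{-2}),\tag{16}$$
locally uniformly on $S(D)$.

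*Step 2: a spectral gap.* By (16) and Lemma 7, each $\zeta_0\ge\zeta_*$ has a neighborhood that contains no eigenvalue of $C$, with high probability. Since $\|C\|\le M$, compactness gives $\varepsilon>0$ such that
$$\lambda_{\max}(C)\le\zeta_*-2\varepsilon\quad\text{with high probability}.\tag{17}$$

*Step 3: concentration near $\zeta_*$.* Take $\zeta_0=\zeta_*$, and shrink $D$ to have radius $2r_1\le\varepsilon$. On the event (17), the function $f=\Phi_C-\Phi_n=\sigma_n(G_C-h_n)$ is holomorphic on $D$ and bounded by a constant.

Let $J=\{\zeta_*+re^{3\pi i/32}:r_0\le r\le r_1\}\subset S(D)$. By Beurling's estimate, the harmonic measure of $J$ in $D\setminus J$, seen from $\zeta_*$, tends to 1 as $r_0\downarrow0$. Fix $r_0>0$ and a disc $V$ about $\zeta_*$ on which this harmonic measure exceeds $5/6$.

By (16) and the mean value inequality, $\mathbb E\sup_J|f|^2=O(n^{-2})$. So $\sup_J|f|\le n^{-9/10}$ with high probability. The maximum principle for the subharmonic function $\log|f|$ then gives
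$$\sup_V|\Phi_C-\Phi_n|=O\big(n^{-\frac9{10}\cdot\frac56}\big)=O(n^{-3/4}).\tag{18}$$

*Step 4: the critical point.* Work on the event where (17) and (18) hold. There $\Phi_C\to\Phi$ uniformly on $V$. By (15), $\Phi'(\zeta_*)=0$ and $\Phi''(\zeta_*)=2/(\sigma c)^2$. So $\Phi_C$ has a real critical point $\zeta_C=\zeta_*+o(1)$, and
$$2\sigma_n\operatorname{tr}(\zeta_C-C)^{-3}=\Phi_C''(\zeta_C)=2/(\sigma c)^2+o(1).$$
The function $\Phi_C$ is convex on $V\cap\mathbb R$, so $\Phi_C(\zeta_C)$ is its minimum there. By (15), the minimum of $\Phi_n$ there is $E_n$ for large $n$. Now (18) gives $\Phi_C(\zeta_C)=E_n+O(n^{-3/4})$. The bounds on $\zeta_C-\lambda$ follow from (17), after decreasing $\varepsilon$ if necessary. ∎

### 6.2. The Airy point process

The remaining step is a standard steepest descent argument (compare [CP]). We include it because we need uniformity in $C$.

**Proposition 11.** For $t_n\to t\in T$ and fixed $k$, the vector $\big((cn)^{2/3}(x_i(t_n)-e_n(t_n))\big)_{i\le k}$ converges in law to $(\mathcal A_i(0))_{i\le k}$.

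*Proof.* Since $C$ is independent of $W_{t_n}$, it suffices to treat an arbitrary deterministic sequence of matrices $C$ satisfying the conclusions of Proposition 10. Let $\lambda_j$ be the eigenvalues of $C$. By [BH, J], the eigenvalues of $X$ form a determinantal process with kernel
$$\frac n{(2\pi i)^2\sigma_n}\int dw\oint dz\ \frac{e^{\frac n{2\sigma_n}((w-y)^2-(z-x)^2)}}{w-z}\prod_j\frac{w-\lambda_j}{z-\lambda_j}.$$
The $z$-contour encircles the $\lambda_j$ counterclockwise. The $w$-contour is an upward vertical line to its right.

Put $s_n=(\sum_j(\zeta_C-\lambda_j)^{-3})^{-1/3}$ and $N'=ns_n/\sigma_n$. By Proposition 10, $N'\sim(cn)^{2/3}$. Substitute
$$z=\zeta_C+s_nZ,\quad w=\zeta_C+s_nZ',\quad x=\Phi_C(\zeta_C)+\xi/N',\quad y=\Phi_C(\zeta_C)+\xi'/N'.$$
Use $\Phi_C'(\zeta_C)=0$. Up to a conjugation that does not affect determinants, the rescaled kernel is
$$K_n(\xi,\xi')=\frac1{(2\pi i)^2}\iint\frac{e^{\Psi_n(Z')-\xi'Z'-\Psi_n(Z)+\xi Z}}{Z'-Z}\,dZ\,dZ',$$
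where
$$\Psi_n(Z)=\sum_j\psi\Big(\frac{s_nZ}{\zeta_C-\lambda_j}\Big),\qquad\psi(v)=\log(1+v)-v+\frac{v^2}2.$$
We have $\Psi_n(Z)\to Z^3/3$ locally uniformly. Moreover
$$\frac d{dr}\operatorname{Re}\psi(re^{i\vartheta})=\frac{r^2(\cos3\vartheta+r\cos2\vartheta)}{|1+re^{i\vartheta}|^2}.$$
This is at most $-r^2/(4+4r)$ for $\vartheta=\pm\pi/3$, and at least $r^2/(4+4r)$ for $\vartheta=\pm4\pi/5$. So there is $\varepsilon'>0$ such that, for $|Z|\ge1$, we have $\operatorname{Re}\Psi_n(Z)\le-\varepsilon'|Z|^2$ on the first pair of rays and $\operatorname{Re}\Psi_n(Z)\ge\varepsilon'|Z|^2$ on the second.

Deform the $Z'$-contour to the rays of angle $\pm\pi/3$, joined by a vertical segment on $\operatorname{Re}Z'=1$. Deform the $Z$-contour to the rays of angle $\pm4\pi/5$, joined by a vertical segment on $\operatorname{Re}Z=-1$. For large $n$ no pole is crossed, and the Gaussian factors justify the deformation at infinity.

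By dominated convergence, $K_n$ converges to the Airy kernel. For each $L$ we also have $K_n(\xi,\xi')=O(e^{-\xi-\xi'})$ on $[-L,\infty)^2$. By Hadamard's inequality, the Fredholm series for the joint generating functions of particle counts in intervals bounded below converge. This gives convergence of the top $k$ particles, centered at $\Phi_C(\zeta_C)$. Finally, $N'(\Phi_C(\zeta_C)-E_n)=O(n^{-1/12})$. ∎

## 7. Proofs of the main results

**Proof of Theorem 1(b).** The statement about the density was proved after Lemma 8. We have $N\theta^2=4/c^2$ and $e''(t)=-c^2/2$. So Lemma 5 and Taylor's formula give
$$N\big(e_n(t+\theta\tau)-e_n(t)-\theta\tau e_n'(t)\big)\to-\tau^2.$$
Apply Proposition 11 with $t_n=t+\theta\tau$. For each fixed $\tau$, it shows that $(\mathcal L_i^n(\tau)+\tau^2)_i$ converges to the Airy point process.

*Tightness.* By log-concavity, the means $\mathbb E\mathcal L_i^n(\tau)$ converge for each $\tau$. Their partial sums over $i$ are concave by (5), so the convergence is locally uniform. Since $N^2\theta/n=2$, (4) bounds the fourth moment of a centered increment of $\mathcal L_i^n$ by $12|\tau-\tau'|^2$. Kolmogorov's criterion gives tightness.

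*The Gibbs property of the limit.* Let $\mathcal L$ be a subsequential limit. At each fixed time its curves are almost surely strictly ordered. Each $\mathcal L^n$ has the Brownian Gibbs property of variance 2.

Consider $k$ bridges conditioned to avoid each other and a continuous floor. Their law depends continuously on the endpoints and the floor, wherever the endpoints are strictly ordered and lie strictly above the floor. Indeed, the avoidance event has positive probability, and touching without crossing has probability zero [CH, §2]. So the Gibbs property passes to $\mathcal L$. In particular its curves do not intersect.

*Identification.* The variable $\mathcal L_1(\tau)+\tau^2$ has the law of $\mathcal A_1(0)$ for every $\tau$, so Theorem A applies. For each $\tau$, adding the independent variable $\mathfrak l\tau+\mathfrak c$ leaves the law of $\mathcal A_1(\tau)$ unchanged. The characteristic function of $\mathfrak l\tau+\mathfrak c$ therefore equals 1 near the origin. Hence $\mathfrak l=\mathfrak c=0$, which proves (2). ∎

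**Proof of Theorem 1(a).** By Lemmas 3 and 5, only the convergence of $x_1(t)$ remains. Put $m_n(t)=\mathbb Ex_1(t)$. Since $\operatorname{Var}x_1(t)\le1/n$, it suffices to show that $m_n(t)\to e(t)$.

This holds on $T$ by Proposition 11, and at $t=0,1$ by (H) and (6). The function $m_n$ is concave, while $e$ is continuous and is affine on each component of $[0,1]\setminus T$. So $\liminf m_n\ge e$ everywhere. The reverse inequality follows from (13). ∎

**Proof of Theorem 1(c).** Let $I$ be a compact interval inside an open interval on which $e$ is affine. Put $h=n^{-1/3}$ and
$$Q_n(t)=h^{-2}\big(2m_n(t)-m_n(t+h)-m_n(t-h)\big)\ge0.$$
Then $\int_IQ_n\,dt$ is at most the mass that the positive measure $-m_n''$ gives to $I+[-h,h]$. This mass tends to 0, because the concave functions $m_n$ converge to an affine function near $I$. By Fatou's lemma, $\liminf_nQ_n(t)=0$ for almost every $t\in I$.

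Suppose (2) holds at $t$ for some $c>0$ and some affine centering. By log-concavity the means converge. Take their second difference at $\tau=0,\pm\tau_0$, where $\tau_0=c^{4/3}/2$, so that $\theta\tau_0=h$. This gives $c^{2/3}Q_n(t)\to2\tau_0^2>0$. So such $t$ form a null set. ∎

**Proof of Corollary 2.** Call $s\in[0,1]$ *thick* if $\rho_s([e(s)-h,\infty))/h^2\to\infty$ as $h\downarrow0$. We claim that $e$ is not affine between two thick times $r<s$.

Choose $h>0$ so that both masses exceed $m=4h^2/(s-r)$, and put $k=\lfloor mn\rfloor$. Then $\liminf\mathbb Ex_k(r)\ge e(r)-h$, and likewise at $s$. Remove the floor under the top $k$ paths on $[r,s]$, and use the matrix model for these $k$ paths. This gives
$$\mathbb Ex_1\big(\tfrac{r+s}2\big)\ge\tfrac12\mathbb E[x_k(r)+x_k(s)]+\mathbb E\lambda_{\max}(W'),$$
where $W'$ is a $k\times k$ GUE matrix with entry variance $(s-r)/(4n)$. The last term tends to $\sqrt{m(s-r)}=2h$. So $e(\frac{r+s}2)\ge\frac12(e(r)+e(s))+h$, which proves the claim.

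In case 1 the times 0 and 1 are thick, so $T$ is nonempty. Both integrals in Theorem 1(a) diverge, so $T=(0,1)$.

In case 2 let $\hat e(s)=\max\operatorname{supp}\rho_s$. Divide (5) by $k=\lfloor mn\rfloor$, let $n\to\infty$, and then let $m\downarrow0$. This shows that $\hat e$ is concave. We have $\hat e\le e$ by (13), with equality on $T\cup\{0,1\}$. Since $e$ is affine on each component of $[0,1]\setminus T$, it follows that $\hat e=e$. The square-root edge now makes every $s\in(0,1)$ thick. So $e$ is affine on no interval, and $T=(0,1)$. ∎

## References

[AdH] A. Adhikari, J. Huang, *Dyson Brownian motion for general β and potential at the edge*, Probab. Theory Related Fields 178 (2020).

[AH1] A. Aggarwal, J. Huang, *Strong characterization for the Airy line ensemble*, arXiv:2308.11908.

[AH2] A. Aggarwal, J. Huang, *Local statistics and concentration for non-intersecting Brownian bridges with smooth boundary data*, arXiv:2308.04318.

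[BH] E. Brézin, S. Hikami, *Correlations of nearby levels induced by a random potential*, Nuclear Phys. B 479 (1996).

[BL] H. J. Brascamp, E. H. Lieb, *On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems*, J. Funct. Anal. 22 (1976).

[CH] I. Corwin, A. Hammond, *Brownian Gibbs property for Airy line ensembles*, Invent. Math. 195 (2014).

[CMP] P. Cardaliaguet, S. Munoz, A. Porretta, *Free boundary regularity and support propagation in mean field games and optimal transport*, arXiv:2308.00314.

[CP] M. Capitaine, S. Péché, *Fluctuations at the edges of the spectrum of the full rank deformed GUE*, Probab. Theory Related Fields 165 (2016).

[DK] S. Delvaux, A. Kuijlaars, *A phase transition for nonintersecting Brownian motions, and the Painlevé II equation*, Int. Math. Res. Not. (2009).

[DKV] E. Daems, A. Kuijlaars, W. Veys, *Asymptotics of non-intersecting Brownian motions and a 4×4 Riemann–Hilbert problem*, arXiv:math/0701923.

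[E] B. Eynard, *A short note about Morozov's formula*, arXiv:math-ph/0406063.

[G] A. Guionnet, *First order asymptotics of matrix integrals; a rigorous approach towards the understanding of matrix models*, Comm. Math. Phys. 244 (2004).

[GZ] A. Guionnet, O. Zeitouni, *Large deviations asymptotics for spherical integrals*, J. Funct. Anal. 188 (2002); addendum, 216 (2004).

[H] J. Huang, *Edge universality for nonintersecting Brownian bridges*, arXiv:2011.01752.

[HT] U. Haagerup, S. Thorbjørnsen, *A new application of random matrices: $\mathrm{Ext}(C^*_{\rm red}(F_2))$ is not a group*, Ann. of Math. 162 (2005).

[HXX] J. Huang, S. Xu, Y. Xu, *Dynamical edge universality and the Airy$_\beta$ line ensemble*, arXiv:2611.25364.

[J] K. Johansson, *Universality of the local spacing distribution in certain ensembles of Hermitian Wigner matrices*, Comm. Math. Phys. 215 (2001).

[K] M. Kosmakov, *A two-HCIZ Gaussian matrix model for non-intersecting Brownian bridges*, arXiv:2510.22120.

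[Mo] A. Morozov, *Pair correlator in the Itzykson–Zuber integral*, Modern Phys. Lett. A 7 (1992).

[Mu] S. Munoz, *Optimal regularity at the free boundary in one-dimensional first-order mean field games*, arXiv:2605.06871.

[NV] T. Neuschel, M. Venker, *Boundary asymptotics of non-intersecting Brownian motions: Pearcey, Airy and a transition*, arXiv:2212.03816.

[W] X. Wu, *Applications of optimal transport to Dyson Brownian motions and beyond*, arXiv:2412.17389.
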